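\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm,a4paper]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\title{The symplectic Markov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Agin and Weiss proved that in higher dimensions the Dirichlet spectrum, which is attached to a one-parameter diagonal flow, is an interval. For the full diagonal group the opposite is expected. By a conjecture going back to Cassels, Swinnerton-Dyer and Margulis, a compact subset of $SL_d(\R)/SL_d(\Z)$, $d\geq3$, contains only finitely many compact orbits, so that their minima form a discrete set. We show that the analogous statement fails for $Sp_{2n}$, for every $n\geq2$, even if one counts only irreducible compact orbits. The minima of these orbits are dense in an interval $[0,c]$, and a single compact set contains polynomially many of them, coming from distinct totally real fields. The proof is a higher rank version of the folding of continued fractions.
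\end{abstract}

\section{Introduction}

A term is printed in bold at the place where it is defined.

Write vectors of $\R^{2n}$ as $\vec v=(x_1,\dots,x_n,y_1,\dots,y_n)$, and let $\norm{\cdot}$ be the maximum norm. Let $\boldsymbol{\cY_n}=Sp_{2n}(\R)/Sp_{2n}(\Z)$ be the space of lattices in $\R^{2n}$ which are self-dual for the symplectic form $\sum_j(x_jy_j'-y_jx_j')$. \textbf{The full diagonal group} $A\subset Sp_{2n}(\R)$ consists of the matrices
$$a_t:=\diag(e^{t_1},\dots,e^{t_n},e^{-t_1},\dots,e^{-t_n}),\qquad t\in\R^n.$$
Put
$$\boldsymbol{\cN(\vec v)}:=\max_j|x_jy_j|=\inf_{t\in\R^n}\norm{a_t\vec v}^2,$$
and define \textbf{the minimum} of $\Lambda\in\cY_n$ by
$$\boldsymbol{\mu(\Lambda)}:=\inf\{\cN(\vec v)\mid \vec 0\neq\vec v\in\Lambda\}.$$
The function $\mu$ is $A$-invariant. By Mahler's criterion the set $\{\mu\geq\varepsilon\}$ is compact for every $\varepsilon>0$.

For $n=1$ the numbers $1/\mu(\Lambda)$ form the classical Markov spectrum, and by a theorem of Hall \cite{Hall} the minima of compact orbits are dense in an interval $[0,c]$. Direct sums of planar lattices carry this over to every $n$, but only because they are assembled from rank one pieces. The question in higher rank is what happens when all such examples are excluded.

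Call $t$ \textbf{a period} of $\Lambda$ if $a_t\Lambda=\Lambda$. We say that a compact orbit $A\Lambda$ is \textbf{irreducible} if the coordinates $t_1,\dots,t_n$ of every nonzero period are linearly independent over $\Q$. Equivalently, every nontrivial element of the stabilizer of $\Lambda$ in $A$ generates a Zariski dense subgroup of $A$ (compare \cite{PR}). In particular no nonzero period lies on a wall of a Weyl chamber. Define \textbf{the symplectic Markov spectrum} to be
$$\boldsymbol{\mathbb{M}_n}:=\{\mu(\Lambda)\mid \Lambda\in\cY_n,\ A\Lambda\text{ is compact and irreducible}\}.$$

Our first result is:

\begin{Theorem}\label{T1}
For every $n\geq2$ there is $c>0$ such that the closure of $\mathbb{M}_n$ contains $[0,c]$. In particular, some compact subset of $\cY_n$ contains infinitely many irreducible compact $A$-orbits.
\end{Theorem}

Theorem \ref{T1} should be compared with two lines of earlier work. The first concerns one-parameter flows, whose spectra are flexible. In \cite{AW}, Agin and Weiss proved that the Dirichlet spectrum of $m\times n$ matrices is an interval unless $m=n=1$. In \cite{CWZ}, Cheung, Wang and Zhang found a Hall ray in two-dimensional Lagrange spectra.

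The second concerns groups of higher rank, which are expected to be rigid. In \cite{CSD}, Cassels and Swinnerton-Dyer proved a strong isolation theorem for compact orbits of the diagonal group in $SL_3(\R)/SL_3(\Z)$, and Lindenstrauss and Weiss extended it in \cite{LW}. It is conjectured that for $d\geq3$ a compact subset of $SL_d(\R)/SL_d(\Z)$ contains only finitely many compact orbits (see \cite{Mar}, \cite{ELMV}). In \cite{ELMV}, Einsiedler, Lindenstrauss, Michel and Venkatesh proved that such a set contains $O_\varepsilon(X^\varepsilon)$ compact orbits of discriminant at most $X$. Irregular orbit closures in higher rank were found by Rees (see \cite{LW}), by Maucourant \cite{Mau} and by others. The closest result to ours is due to Wang and Wei \cite{WW}, who constructed bounded $A$-orbits in $\cY_n$ with non-homogeneous closures, using an embedded copy of $SL_2(\R)$. None of these irregular orbits is compact. We know of no earlier example, for a simple real Lie group of higher rank, of infinitely many irreducible compact orbits of a split Cartan subgroup inside a compact part of a noncompact quotient.

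\subsection{A quantitative form of the main result}

Let $\boldsymbol{\cO(\Lambda)}$ be the ring of real diagonal $2n\times2n$ matrices which map $\Lambda$ into itself. It depends only on the orbit $A\Lambda$. The next theorem shows that the bound $O_\varepsilon(X^\varepsilon)$ of \cite{ELMV} has no analogue for irreducible orbits in $\cY_n$.

\begin{Theorem}\label{T2}
For every $n\geq2$ there are $\theta>0$ and a compact set $\Omega\subset\cY_n$ with the following property. For all large $X$, the set $\Omega$ contains at least $X^\theta$ irreducible compact orbits $A\Lambda$, whose rings $\cO(\Lambda)$ are orders of discriminant at most $X$ in pairwise non-isomorphic totally real fields of degree $2n$.
\end{Theorem}

Here is an outline. In section 2 we introduce a family of number fields with explicit units. In section 3 we use them to attach a compact orbit $A\Lambda_\xi\subset\cY_n$ to every rational $\xi\in(0,1)$. In section 4 we show that $\mu(\Lambda_\xi)$ is governed by the continued fraction of $\xi$ (Theorem \ref{T3}). This is the heart of the paper, and Theorems \ref{T1} and \ref{T2} are deduced from it in section 5. Four algebraic lemmas are stated and proved in section 6.

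The ideas have several sources. For $n=1$ our construction amounts to closing up the continued fraction of $\xi$ with its mirror image. This is folding (see \cite{PS}), and related constructions of low-lying closed geodesics appear in \cite{McM} and \cite{Mer}. Our fields are variants of those of Ankeny, Brauer and Chowla \cite{ABC}; fields of this kind were used in \cite{ELMV} and \cite{Sh} to produce compact orbits which escape to the cusp. The use of nonvanishing principal minors to reduce a bound in rank $n$ to a bound in rank one is taken from \cite[Lemma 2.1]{WW}.

\section{A family of number fields}

Fix $n\geq2$. For distinct positive rationals $b_1,\dots,b_n$ let
$$\cB:=\{\pm b_1,\dots,\pm b_n\},\qquad \Pi(u):=\prod_{j=1}^n(u^2-b_j^2),\qquad \epsilon_j(u):=\frac{u-b_j}{u+b_j}.$$
When $n=2$ we always take $(b_1,b_2)=(1,2)$. Define $\Phi$ and $R$ by
$$
\begin{array}{lll}
\Phi=1, & R=u^n & \text{if $n$ is odd},\\[2pt]
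\Phi=u^2, & R=u^{n-1}+u^{-1}\quad & \text{if $n\geq4$ is even},\\[2pt]
\Phi=(u^2-3)^2,\quad & R=u/(u^2-3) & \text{if $n=2$},
\end{array}
$$
and put
$$G:=\frac{\Pi}{\Phi},\qquad \cK(x,x'):=\frac{R(x)+R(x')}{x+x'}.$$
Let $S\subset\mathbb{P}^1(\mathbb{C})$ be the set of poles of $R$. In the three cases it is $\{\infty\}$, $\{0,\infty\}$ and $\{\pm\sqrt3\}$.

Our fields are generated by a solution of $G(u)=1/r$, that is, by a root of the even polynomial $r\Pi-\Phi$. The $2n$ roots come in pairs $\pm\zeta_j$, so the Galois group acts on $\Q^n$ by signed permutations. We call the group \textbf{large} if it is transitive on the roots and irreducible on $\Q^n$. We need the following properties.

\begin{enumerate}[(A)]
\item $G$ is even and $R$ is odd. The zeros of $G$ are the points of $\cB$, and they are simple. The poles of $G$ are the points of $S$, and at each of them the order of $G$ is twice that of $R$.
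\item The values of the functions $\epsilon_j$ on $S$ are algebraic units.
\item If $\varnothing\neq J\subset\cB$ and $J\cap(-J)=\varnothing$, then the matrix $(\cK(c,c'))_{c,c'\in J}$ is invertible.
\item The Galois group of $r\Pi-\Phi$ over the rational function field $\Q(r)$ is large.
\end{enumerate}

Property (A) is immediate. For (B) we have $\epsilon_j(\infty)=1$ and $\epsilon_j(0)=-1$, and when $n=2$ we have $\epsilon_1(\sqrt3)=2-\sqrt3$ and $\epsilon_2(\sqrt3)=-(2-\sqrt3)^2$. By Lemmas \ref{L1} and \ref{L2} we can choose the $b_j$ so that (C) and (D) hold. We fix such a choice.

Consider the $2n$-dimensional rational vector space
$$\boldsymbol{W}:=\{f/\Phi\mid f\in\Q[u],\ \deg f<2n\},$$
with the bilinear form
$$\boldsymbol{\omega(g,h)}:=\sum_{c\in\cB}\frac{g(c)\,h(-c)}{G'(c)}.$$
It is alternating because $G'$ is odd. For $c\in\cB$ the function $\phi_c:=G/(u-c)$ lies in $W$, takes the value $G'(c)$ at $c$, and vanishes at the other points of $\cB$. So the $\phi_c$ form a basis of $W$, we have
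\begin{equation}\label{eq:phi}
\omega(\phi_c,h)=h(-c),
\end{equation}
and $\omega$ is nondegenerate.

For $g\in\Q(u)$ let $[g]$ be the sum of the principal parts of $g$ at the points of $S$. Here the principal part at $\infty$ means the polynomial part, including the constant term. The space $W$ consists of all rational sums of principal parts of order at most $2m$ at a finite pole of $R$ of order $m$, and of degree at most $2m-1$ if $\infty$ is a pole of $R$ of order $m$. Thus the ring of functions $\rho\in\Q(u)$ with no pole in $S$ acts on $W$ by
$$\rho*g:=[\rho g].$$
The eigenvalues of this operator are the values of $\rho$ on $S$. We write $\bar\rho(u):=\rho(-u)$.

\begin{Claim}\label{C1}
Let $g,h\in W$. Then $\omega(\rho*g,h)=\omega(g,\bar\rho*h)$, and for all small $\tau$
\begin{equation}\label{eq:level}
\omega(g,h)=\sum_{G(\zeta)=\tau}\frac{g(\zeta)\,h(-\zeta)}{G'(\zeta)}.
\end{equation}
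\end{Claim}

\textbf{Proof of Claim \ref{C1}.} By the residue theorem, the right side of (\ref{eq:level}) equals
\begin{equation}\label{eq:res}
-\sum_{z\in S}\Res_z\frac{g\,\bar h}{G-\tau}\,du.
\end{equation}
(For $n=2$ there is no residue at $\infty$, since $g\bar h=O(u^{-2})$ and $G(\infty)=1$.) At a pole of $R$ of order $m$, the differential $g\bar h\,du$ has a pole of order at most $4m$, while $(G-\tau)^{-1}-G^{-1}$ vanishes to order at least $4m$. So (\ref{eq:res}) does not depend on $\tau$, which proves (\ref{eq:level}).

Now take $\tau=0$. Both $\rho g-[\rho g]$ and $\bar h/G$ are regular at the finite points of $S$, and vanish at $\infty$ if $\infty\in S$. Hence $\omega(\rho*g,h)=-\sum_{z\in S}\Res_z(\rho g\bar h/G)\,du$. In the same way $\omega(g,\bar\rho*h)$ equals this sum. \qed

Define commuting operators on $W$ by
$$\boldsymbol{E_j}\,g:=\epsilon_j*g,\qquad \boldsymbol{\beta}\,g:=(R/G)*g.$$
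Since $\epsilon_j\bar\epsilon_j=1$, each $E_j$ preserves $\omega$. By (A) we have $\beta^2=0$. Since $R/G$ is odd, $\omega(\beta g,h)=-\omega(g,\beta h)$. It follows that $1+\xi\beta$ preserves $\omega$ for every $\xi\in\Q$, and that the form
$$\boldsymbol{B(g,h)}:=\omega(g,\beta h)$$
is symmetric. Finally, $\beta\phi_c=[R/(u-c)]=(R(u)-R(c))/(u-c)$. So by (\ref{eq:phi}),
\begin{equation}\label{eq:B}
B(\phi_c,\phi_{c'})=(\beta\phi_{c'})(-c)=\cK(c,c')\qquad(c,c'\in\cB,\ c'\neq-c).
\end{equation}

\section{Compact orbits on $\cY_n$}

For large $r$ the solutions of $G(u)=1/r$ are real numbers $\pm\zeta_1,\dots,\pm\zeta_n$ with $|\zeta_j-b_j|\asymp1/r$. Define $\iota_r:W\to\R^{2n}$ by
$$\boldsymbol{\iota_r(g)}:=\Big(\frac{g(\zeta_1)}{G'(\zeta_1)},\dots,\frac{g(\zeta_n)}{G'(\zeta_n)},\ g(-\zeta_1),\dots,g(-\zeta_n)\Big),$$
and define $\iota_\infty$ by the same formula with $b_j$ in place of $\zeta_j$. By (\ref{eq:level}) these maps carry $\omega$ to the standard symplectic form. Their real linear extensions are therefore isomorphisms, and
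\begin{equation}\label{eq:near}
\iota_\infty\iota_r^{-1}=I+O(1/r).
\end{equation}

Let
$$\boldsymbol{D_j}:=\diag\big(\epsilon_j(\zeta_1),\dots,\epsilon_j(\zeta_n),\epsilon_j(-\zeta_1),\dots,\epsilon_j(-\zeta_n)\big).$$
Up to the signs of its entries, $D_j$ equals $a_{\ell_j}$, where the $k$th coordinate of $\ell_j\in\R^n$ is
\begin{equation}\label{eq:log}
\log|\epsilon_j(\zeta_k)|=\begin{cases}-\log r+O(1)&k=j,\\ O(1)&k\neq j.\end{cases}
\end{equation}
In particular $\ell_1,\dots,\ell_n$ is a basis of $\R^n$ when $r$ is large.

With $c=\mp b_j$ we have $\epsilon_j^{\pm1}=1+2c/(u-c)$. So for $g\in W$,
$$\epsilon_j^{\pm1}g=E_j^{\pm1}g+\frac{2c\,g(c)}{u-c}.$$
At the points $\pm\zeta_k$ the functions $1/(u-c)$ and $r\phi_c$ agree. Hence
\begin{equation}\label{eq:mult}
D_j^{\pm1}\,\iota_r=\iota_r\,(E_j^{\pm1}+rF_j^\pm),\qquad\text{where }F_j^\pm g:=2c\,g(c)\,\phi_c.
\end{equation}
The operators $E_j^{\pm1}$ and $F_j^\pm$ do not depend on $r$.

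By Lemma \ref{L4} we can fix a lattice $M\subset W$ which is self-dual for $\omega$ and satisfies $E_jM=M$ for all $j$. We also fix a positive integer $N$ such that:
\begin{itemize}
\item everything said above about large $r$ holds for $r\geq N$;
\item the operators $N\beta^iF_j^\pm\beta^k$, with $i,k\in\{0,1\}$, map $M$ into itself;
\item there are integers $q_0$ and $m_0\geq1$ such that $Nq^2\Pi-\Phi$ has large Galois group over $\Q$ for all large $q\equiv q_0\pmod{m_0}$.
\end{itemize}
The second condition only asks that $N$ be divisible by a fixed integer, so by Lemma \ref{L3} the three conditions are compatible. From now on implied constants may depend on all the choices made so far.

For a reduced fraction $\xi=p/q\in(0,1)$ we set $r:=Nq^2$ and define \textbf{the lattice attached to $\boldsymbol{\xi}$} by
$$\boldsymbol{\Lambda_\xi}:=\iota_r\big((1+\xi\beta)M\big).$$

\begin{Claim}\label{C2}
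We have $\Lambda_\xi\in\cY_n$, and $D_j\Lambda_\xi=\Lambda_\xi$ for all $j$. The orbit $A\Lambda_\xi$ is compact.
\end{Claim}

\textbf{Proof of Claim \ref{C2}.} The lattice $\Lambda_\xi$ is self-dual because $1+\xi\beta$ and $\iota_r$ are symplectic. Since $\beta$ commutes with $E_j$ and $\beta^2=0$,
$$(1+\xi\beta)^{-1}(E_j^{\pm1}+rF_j^\pm)(1+\xi\beta)=E_j^{\pm1}+N(q-p\beta)F_j^\pm(q+p\beta).$$
The right side maps $M$ into itself, so $D_j^{\pm1}\Lambda_\xi\subset\Lambda_\xi$ by (\ref{eq:mult}). Thus the independent vectors $2\ell_1,\dots,2\ell_n$ are periods. \qed

\begin{Claim}\label{C3}
If $q$ is large and $q\equiv q_0\pmod{m_0}$, then $A\Lambda_\xi$ is irreducible. Moreover, $\cO(\Lambda_\xi)$ is an order containing $\epsilon_1^{\pm1}$ in the totally real field $K_q:=\Q[u]/(Nq^2\Pi-\Phi)$.
\end{Claim}

\textbf{Proof of Claim \ref{C3}.} The Galois group is transitive, so $K_q$ is a field of degree $2n$, and the natural map $W\to K_q$ is bijective. In the coordinates $\iota_r$, multiplication by any element of $K_q$ is diagonal. A diagonal matrix which maps $\Lambda_\xi$ into itself therefore induces a $K_q$-linear map of $K_q$, so it is multiplication by some $\rho\in K_q$. Together with Claim \ref{C2} this gives the assertion about $\cO(\Lambda_\xi)$.

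If $t\neq0$ is a period, then $a_t$ corresponds to an element $\rho$ with $\rho(\pm\zeta_j)=e^{\pm t_j}$. The group
$$\Big\{k\in\Z^n\ \Big|\ \sum_jk_jt_j=0\Big\}=\Big\{k\in\Z^n\ \Big|\ \prod_j\rho(\zeta_j)^{k_j}=1\Big\}$$
is Galois invariant and spans a proper subspace of $\Q^n$. As the Galois group is large, this subspace is zero. \qed

\section{A transference theorem}

For a reduced fraction $\xi=p/q\in(0,1)$ put
$$\boldsymbol{\kappa(\xi)}:=\min\{\,Q\,|Q\xi-P|\ \mid\ P,Q\in\Z,\ 0<Q<q\,\}.$$

\begin{Theorem}\label{T3}
\begin{enumerate}[(i)]
\item We have $\mu(\Lambda_\xi)\asymp\kappa(\xi)$, uniformly in $\xi$.
\item There are $\gamma,\eta_0>0$ and an integer $m_1\geq1$ with the following property. Let $0<\eta<\eta_0$. Suppose that $\xi=p/q$ and a pair of coprime integers $(P_*,Q_*)$ vary along a sequence in such a way that
\begin{itemize}
\item $(P_*,Q_*)\equiv(0,1)\pmod{m_1}$;
\item $Q_*\to\infty$, \ $Q_*/q\to0$ \ and \ $Q_*|Q_*\xi-P_*|\to\eta$;
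\item $Q|Q\xi-P|\geq1/6$ whenever $0<Q<q$ and $(P,Q)$ is not a multiple of $(P_*,Q_*)$.
\end{itemize}
Then $\mu(\Lambda_\xi)\to\gamma\eta$.
\end{enumerate}
\end{Theorem}

\textbf{\textit{Proof of Theorem \ref{T3}.}} We first show that a good approximation to $\xi$ gives a vector of $\Lambda_\xi$ on which $\cN$ is small. We then show that every such vector is built from good approximations.

Let $\cE$ be the set of nonzero $e\in W$ with $e(b_j)e(-b_j)=0$ for all $j$. For $e\in\cE$ put
$$\nu(e):=\max_{c\in\cB}\Big|\frac{e(c)\,(\beta e)(-c)}{G'(c)}\Big|.$$
We have $\nu(e)>0$. Indeed, $e$ is a combination of the $\phi_c$ with $c\in J:=\{c\in\cB\mid e(c)\neq0\}$, and by (C) and (\ref{eq:B}) the numbers $(\beta e)(-c)$, $c\in J$, cannot all vanish. On $\cE\cap M$ the values of $\nu$ are rationals with bounded denominators, so we may define
$$\gamma:=\min\{\nu(e)\mid e\in\cE\cap M\}>0.$$

\begin{Claim}\label{C4}
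Let $e\in\cE$, let $P,Q$ be integers with $0<Q<q$, and assume that $w:=Q\xi-P$ satisfies $|w|\leq1$. Then $g:=(1+\xi\beta)(Qe-P\beta e)=Qe+w\,\beta e$ satisfies
$$\cN(\iota_rg)=Q|w|\,\big(\nu(e)+O_e(1/Q+Q/q)\big).$$
\end{Claim}

\textbf{Proof of Claim \ref{C4}.} Fix $j$. Choose $c=\pm b_j$ with $e(-c)=0$, and let $\zeta=\pm\zeta_j$ be the root near $c$. Since $Q\xi\notin\Z$ we have $|w|\geq1/q$, and hence $Q/r\leq|w|Q/q$. As $\zeta=c+O(1/r)$, we get
$$g(\zeta)=Q\big(e(c)+O_e(1/Q)\big),\qquad g(-\zeta)=w\big((\beta e)(-c)+O_e(Q/q)\big).$$
The claim follows, because $|x_jy_j|=|g(\zeta)g(-\zeta)/G'(\zeta)|$ for the vector $\iota_rg$. \qed

There are $2^nn!$ sequences $(c_1,\dots,c_n)$ which contain one element of each pair $\pm b_j$. For each of them, (C) and (\ref{eq:B}) allow us to apply the Gram--Schmidt process to $\phi_{c_1},\dots,\phi_{c_n}$ with respect to $B$. This gives $e_1,\dots,e_n\in W$ with
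\begin{equation}\label{eq:GS}
e_j\in\operatorname{span}(\phi_{c_1},\dots,\phi_{c_j}),\qquad B(\phi_{c_l},e_j)=0\ \ (l<j),\qquad B(e_j,e_j)\neq0.
\end{equation}
By (\ref{eq:phi}) we have $\omega(e_i,e_j)=0$ for all $i,j$. Also $\omega(\beta e_i,\beta e_j)=0$, while $\omega(e_i,\beta e_j)\neq0$ exactly when $i=j$. So the vectors $e_j,\beta e_j$ form a basis of $W$. After dividing the $e_j$ by an integer we may assume that
$$M\subset\bigoplus_j(\Z e_j\oplus\Z\beta e_j).$$
We fix these finitely many systems $(e_1,\dots,e_n)$ and call them \textbf{the standard systems}.

\begin{Claim}\label{C5}
There is a constant $C$ with the following property. Let $\delta>0$, and let $\vec v\in\Lambda_\xi$ be nonzero with $\cN(\vec v)<\delta^2$. Then there are a standard system and a nonzero vector
$$h=\sum_j(Q_je_j-P_j\beta e_j)\in M,\qquad P_j,Q_j\in\Z,$$
such that $\cN\big(\iota_r(1+\xi\beta)h\big)=\cN(\vec v)$, and such that for every $j$
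$$|Q_j|\leq C\delta q,\qquad|Q_j\xi-P_j|\leq C\delta,\qquad|Q_j|\,|Q_j\xi-P_j|\leq C\delta^2.$$
\end{Claim}

\textbf{Proof of Claim \ref{C5}.} Choose $t$ with $\norm{a_t\vec v}<\delta$. Replacing $\vec v$ by $D_j^{\pm1}\vec v$ and $t$ by $t\mp\ell_j$ changes neither $\cN(\vec v)$ nor $\norm{a_t\vec v}$. So we may assume that $t=\sum_js_j\ell_j$ with $|s_j|\leq1/2$. By (\ref{eq:log}), $e^{|t_j|}\ll\sqrt r\ll q$ for all $j$. By (\ref{eq:near}) the matrix $a_t\iota_\infty\iota_r^{-1}a_{-t}$ is then bounded. Writing $\vec v=\iota_r(g)$, we conclude that $\norm{a_t\iota_\infty(g)}\ll\delta$.

Let $T_1\geq\dots\geq T_n\geq1$ be the numbers $e^{|t_j|}$ in decreasing order. The last inequality says that for one of our sequences $(c_1,\dots,c_n)$,
\begin{equation}\label{eq:box}
|g(c_j)|\ll\delta T_j,\qquad|g(-c_j)|\ll\delta/T_j\qquad(1\leq j\leq n).
\end{equation}
Take the corresponding standard system. Write $g=(1+\xi\beta)h$ with $h=\sum_j(Q_je_j-P_j\beta e_j)\in M$, and put $w_j:=Q_j\xi-P_j$. Then $g=\sum_j(Q_je_j+w_j\beta e_j)$, and so
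$$w_j\,B(e_j,e_j)=\omega(e_j,g),\qquad Q_j\,B(e_j,e_j)=\omega(g,\beta e_j)=\sum_{c\in\cB}\frac{g(c)\,(\beta e_j)(-c)}{G'(c)}.$$
By (\ref{eq:phi}) and (\ref{eq:GS}), $\omega(e_j,g)$ is a fixed linear combination of $g(-c_1),\dots,g(-c_j)$. Hence (\ref{eq:box}) gives $|w_j|\ll\delta/T_j$.

In the last sum, the terms with $c=c_l$, $l<j$, vanish, because $(\beta e_j)(-c_l)=B(\phi_{c_l},e_j)=0$. By (\ref{eq:box}) all other terms are $O(\delta T_j)$. Hence $|Q_j|\ll\delta T_j$. Since $1\leq T_j\ll q$, the three inequalities follow. \qed

Observe that if $C\delta<1$, then every nonzero pair $(P_j,Q_j)$ in Claim \ref{C5} has $0<|Q_j|<q$.

We now prove (i). If $\mu(\Lambda_\xi)<\delta^2<C^{-2}$, then Claim \ref{C5} and this observation give $\kappa(\xi)\leq C\delta^2$. Since always $\kappa(\xi)\leq1/2$, we get $\kappa(\xi)\ll\mu(\Lambda_\xi)$. Conversely, fix $e\in\cE$ with $e,\beta e\in M$, and apply Claim \ref{C4} to a pair $(P,Q)$ which realizes $\kappa(\xi)$. This gives $\mu(\Lambda_\xi)\ll\kappa(\xi)$.

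For (ii), let $M^+$ be the lattice generated by $M$ and by the vectors of all standard systems. Choose $m_1$ such that $m_1M^+$ and $m_1\beta M^+$ lie in $M$. If $(P_*,Q_*)\equiv(0,1)\pmod{m_1}$, then for $e\in M^+$ we have
\begin{equation}\label{eq:cong}
Q_*e-P_*\beta e\in M\iff e\in M.
\end{equation}
Choose $\eta_0$ so that for $\eta<\eta_0$ the number $\delta:=\sqrt{2\gamma\eta}$ satisfies $C\delta<1$ and $C\delta^2<1/6$.

Applying (\ref{eq:cong}) and Claim \ref{C4} to a fixed $e\in\cE\cap M$ with $\nu(e)=\gamma$, we get $\limsup\mu(\Lambda_\xi)\leq\gamma\eta$.

For the opposite inequality, let $\vec v\in\Lambda_\xi$ be nonzero with $\cN(\vec v)<\delta^2$, and apply Claim \ref{C5}. By the third hypothesis, $(P_j,Q_j)=k_j(P_*,Q_*)$ with $k_j\in\Z$ for every $j$. The $k_j$ are bounded along the sequence, since $k_j^2\,Q_*|Q_*\xi-P_*|\leq C\delta^2$. Thus $h=Q_*e-P_*\beta e$, where $e=\sum_jk_je_j$ belongs to a fixed finite subset of $\cE\cap M^+$. By (\ref{eq:cong}) we have $e\in M$, and so $\nu(e)\geq\gamma$. Claim \ref{C4} now gives $\cN(\vec v)\geq\gamma\eta-o(1)$, uniformly in $\vec v$. Hence $\liminf\mu(\Lambda_\xi)\geq\gamma\eta$. \qed

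\section{Applications; proofs of Theorems \ref{T1} and \ref{T2}}

We recall some facts about continued fractions. Let $\xi=[0;d_1,\dots,d_l]$ have convergents $p_i/q_i$, and put $U_d:=\begin{pmatrix}d&1\\1&0\end{pmatrix}$. The first column of $U_{d_1}\cdots U_{d_i}$ is $(q_i,p_i)^T$, and for $0\leq i<l$ we have
\begin{equation}\label{eq:cf}
q_i|q_i\xi-p_i|=\frac1{[d_{i+1};d_{i+2},\dots,d_l]+[0;d_i,\dots,d_1]}\geq\frac1{d_{i+1}+2}.
\end{equation}
By Legendre's theorem, if $Q>0$ and $Q|Q\xi-P|<1/2$, then $P/Q$ is a convergent.

\subsection{Proof of Theorem \ref{T1}}

Let $0<\eta<\min(\eta_0,1/3)$. Hall's theorem \cite{Hall} states that every real number is the sum of an integer and two infinite continued fractions with partial quotients at most $4$. So we can write
$$1/\eta=d+[0;d_1,d_2,\dots]+[0;d_1',d_2',\dots],\qquad d\geq1,\quad 1\leq d_i,d_i'\leq4.$$
For $k\geq1$ consider
$$\xi_k:=[0;\ \mathbf{u}_k,\ d_k',\dots,d_1',\ d,\ d_1,\dots,d_k,\ \mathbf{w}_k],$$
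where $\mathbf{u}_k$ and $\mathbf{w}_k$ are words in the letters $1,2$, chosen as follows.

Modulo any integer $m$, the semigroup generated by $U_1$ and $U_2$ is a finite group. It contains the two elementary matrices $U_2U_1^{-1}$ and $U_1^{-1}U_2$, hence it contains $SL_2(\Z/m\Z)$ and all the matrices $U_d$. So we can choose $\mathbf{u}_k$ such that the convergent $P_*/Q_*$ which ends just before the letter $d$ satisfies $(P_*,Q_*)\equiv(0,1)\pmod{m_1}$. We can then choose $\mathbf{w}_k$ such that the denominator $q$ of $\xi_k$ satisfies $q\equiv q_0\pmod{m_0}$.

As $k\to\infty$ we have $Q_*\to\infty$ and $Q_*/q\to0$, and $Q_*|Q_*\xi_k-P_*|\to\eta$ by (\ref{eq:cf}). All partial quotients other than $d$ are at most $4$, so (\ref{eq:cf}) and Legendre's theorem give the third hypothesis of Theorem \ref{T3}(ii). Therefore $\mu(\Lambda_{\xi_k})\to\gamma\eta$.

By Claims \ref{C2} and \ref{C3}, the orbit $A\Lambda_{\xi_k}$ is compact and irreducible for large $k$. This proves the first assertion with $c=\gamma\min(\eta_0,1/3)$. For the second, take the compact set $\{\mu\geq c/2\}$. \qed

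\subsection{Proof of Theorem \ref{T2}}

Bourgain and Kontorovich \cite{BK} proved that the denominators of the reduced fractions in $(0,1)$ with all partial quotients at most $50$ have density one in $\mathbb{N}$. So for large $Y$ there are $\gg Y$ such denominators $q\leq Y$ to which Claim \ref{C3} applies. Choose one fraction $\xi$ for each of them.

By (\ref{eq:cf}) we have $\kappa(\xi)\geq1/52$. By Theorem \ref{T3}(i), all the orbits $A\Lambda_\xi$ lie in one compact set $\Omega=\{\mu\geq\varepsilon\}$, with $\varepsilon>0$ independent of $Y$. They are compact and irreducible.

The element $\epsilon_1$ is a unit of $\cO(\Lambda_\xi)$. It generates $K_q$, because $u$ is a M\"obius function of $\epsilon_1$ with rational coefficients. By (\ref{eq:log}), the logarithms of the absolute values of its conjugates are $O(\log Y)$. So the discriminant of $\Z[\epsilon_1]$, and hence that of $\cO(\Lambda_\xi)$, is at most $Y^{C'}$ for a constant $C'$.

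It remains to bound the number of $q$ for which $K_q$ is isomorphic to a given field $K$. The image of $\epsilon_1$ in $K$ determines the image of $u$, and therefore determines $Nq^2=1/G(u)$. There are only finitely many algebraic integers of degree at most $2n$ whose conjugates lie in a given bounded set. So the nonzero vectors in the logarithmic unit lattice of $K$ have length bounded below in terms of $n$ alone. Hence $K$ has $O((\log Y)^{2n})$ units of the size in question.

We thus obtain $\gg Y/(\log Y)^{2n}$ pairwise non-isomorphic fields. Taking $Y=X^{1/C'}$ proves the theorem for any $\theta<1/C'$. \qed

\textbf{Remark.} The conjecture for $SL_d$ is not settled by these results. In the situation of Claim \ref{C3}, the orbit of $\Lambda_\xi$ under the full diagonal group of $SL_{2n}(\R)$ is also compact, by Dirichlet's unit theorem. It has dimension $2n-1$, and Theorem \ref{T3} controls only an $n$-dimensional part of it. The symplectic condition is used in (\ref{eq:box}), where the factors $T_j$ and $1/T_j$ occur in pairs.

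\section{Technical lemmas}

Lemmas \ref{L1} and \ref{L2} were used in section 2 to choose the $b_j$. Lemmas \ref{L3} and \ref{L4}, in which (A)--(D) are assumed, were used in section 3 to choose $N$ and $M$.

\begin{Lemma}\label{L1}
Property (C) holds for $n=2$. For $n\geq3$ it holds for all $(b_1,\dots,b_n)$ outside the zero set of a nonzero polynomial.
\end{Lemma}

\begin{Lemma}\label{L2}
Property (D) holds for $n=2$. For $n\geq3$ it holds for all $(b_1,\dots,b_n)$ outside the zero set of a nonzero polynomial.
\end{Lemma}

\begin{Lemma}\label{L3}
For every positive integer $N$ outside finitely many square classes, there are $q_0$ and $m_0\geq1$ such that $Nq^2\Pi-\Phi$ has large Galois group over $\Q$ for all large $q\equiv q_0\pmod{m_0}$.
\end{Lemma}

\begin{Lemma}\label{L4}
There is a lattice $M\subset W$ which is self-dual for $\omega$ and satisfies $E_jM=M$ for all $j$.
\end{Lemma}

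\subsection{Proofs}

\textbf{Proof of Lemma \ref{L1}.} For $n=2$ we have
$$\cK(c,c')=\frac{cc'-3}{(c^2-3)(c'^2-3)}.$$
The diagonal entries are nonzero, and $(c^2-3)(c'^2-3)-(cc'-3)^2=-3(c-c')^2$. This gives (C).

For any odd real rational function $R$, write $\cK_R(x,x')=(R(x)+R(x'))/(x+x')$. Its rank is the least number of products $f(x)f'(x')$ of one-variable rational functions needed to write it as a sum. For our functions $R$ with $n\geq3$, the kernel $\cK_R$ is
$$\sum_{i=0}^{n-1}(-1)^ix^ix'^{\,n-1-i}\qquad\text{or}\qquad\frac1{xx'}+\sum_{i=0}^{n-2}(-1)^ix^ix'^{\,n-2-i},$$
and has rank $n$. So it suffices to prove the following: if $\cK_R$ has rank at least $k$, then $\det(\cK_R(x_i,x_j))_{i,j\leq k}$ is not identically zero.

We use induction on $k$. For $k=1$ the determinant is $R(x_1)/x_1$. Let $k\geq2$, and fix a real $x_1\neq0$ for which $\varrho:=R(x_1)$ is finite and nonzero. The Schur complement
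$$\cK'(x,x'):=\cK_R(x,x')-\frac{\cK_R(x,x_1)\,\cK_R(x_1,x')}{\cK_R(x_1,x_1)}$$
has rank at least $k-1$. The function $xR(x)$ is not constant, since otherwise $\cK_R$ would have rank at most one. Following Richards \cite{Ri}, put
$$\widetilde R(x):=\frac{x_1R(x)-\varrho x}{x_1\varrho-xR(x)},\qquad f(x):=\frac{x_1\varrho-xR(x)}{x+x_1}.$$
Then $\widetilde R$ is odd, and
$$\varrho\,\cK'(x,x')=f(x)f(x')\,\cK_{\widetilde R}(x,x').$$
Indeed, after multiplication by $(x+x')(x+x_1)(x'+x_1)$ both sides become
$$\varrho\,(R(x)+R(x'))(xx'+x_1^2)-x_1(x+x')(R(x)R(x')+\varrho^2).$$
So $\cK_{\widetilde R}$ has rank at least $k-1$. By induction $\det(\cK'(x_i,x_j))_{2\leq i,j\leq k}$ is not identically zero, and our determinant is $\varrho/x_1$ times this one. \qed

\textbf{Proof of Lemma \ref{L2}.} We first arrange the following condition.

\begin{quote}
$(*)$ The critical points of $G:\mathbb{P}^1\to\mathbb{P}^1$ which are not poles are simple, and two of them, $\zeta$ and $\zeta'$, have the same image only if $\zeta'=\pm\zeta$.
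\end{quote}

For $n=2$ we have $G=1+w-2w^2$ with $w=1/(u^2-3)$. The critical points in question are $0$, $\infty$ and $\pm\sqrt7$. They are simple, with values $4/9$, $1$ and $9/8$. So $(*)$ holds.

For $n\geq3$ write $\Pi(u)=H(u^2)$, and form a list of $n$ numbers as follows, counting zeros with multiplicity. If $n$ is odd, take $H(0)$ and the values of $H$ at the zeros of $H'$. If $n$ is even, take the values of $H'$ at the zeros of $vH'(v)-H(v)$; these are the finite critical values of $H(v)/v$. If the listed numbers are distinct, then $(*)$ holds.

The product of the squared differences of the listed numbers is a polynomial in the coefficients of the monic polynomial $H$. It does not vanish for $H=v^n-nv$ in the odd case, nor for $H=v^n+n-1$ in the even case. Since every monic complex polynomial has the form $\prod_j(v-b_j^2)$, it is a nonzero polynomial in $b_1,\dots,b_n$.

Now assume $(*)$. The Galois group contains the monodromy group $\Gamma$ of the covering $G$. The group $\Gamma$ is transitive on the $2n$ roots, and is generated by the local monodromies around the finite critical values. By $(*)$ each generator is a reflection of $\Q^n$. It is a sign change of one coordinate if the critical point is $0$ or $\infty$. Otherwise it is a map $(t_i,t_j)\mapsto\pm(t_j,t_i)$ which fixes the remaining coordinates.

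By transitivity, the pairs $\{i,j\}$ which occur form a connected graph on $\{1,\dots,n\}$. Choose a spanning tree. After changing the signs of some coordinates, its edges correspond to ordinary transpositions, so $\Gamma$ contains the symmetric group. The only proper nonzero subspaces invariant under the symmetric group are the line $\Q(1,\dots,1)$ and its orthogonal complement. As $\Gamma$ is orthogonal, it suffices to show that this line is not $\Gamma$-invariant.

By transitivity on all $2n$ roots, some generator is a sign change or a map $(t_i,t_j)\mapsto(-t_j,-t_i)$. For $n\geq3$ both kinds move the line. For $n=2$ the critical point $0$ gives a sign change, which moves it. \qed

\textbf{Proof of Lemma \ref{L3}.} The splitting field of $r\Pi-\Phi$ over $\Q(r)$ has finitely many subfields containing $\Q(r)$. So it contains $\sqrt{r/N}$ only for $N$ in finitely many square classes. For any other $N$, and an indeterminate $q$, the Galois group of $Nq^2\Pi-\Phi$ over $\Q(q)$ is the group in (D).

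We use Hilbert's irreducibility theorem in the form proved by Schinzel \cite{Sch}: a polynomial in $\Q[q,T]$ which is irreducible over $\Q(q)$ stays irreducible over $\Q$ for all integers $q$ in some arithmetic progression. Apply it to the minimal polynomial of a primitive element of the splitting field. For all but finitely many $q$ in the progression, specialization then preserves the Galois group together with its action on the roots. \qed

\textbf{Proof of Lemma \ref{L4}.} Let $L:=\beta W$, and let $L'$ be the span of $\phi_{b_1},\dots,\phi_{b_n}$. Both are isotropic. By (C) and (\ref{eq:B}), $\beta$ is injective on $L'$, and it vanishes on $L$. So $L$ and $L'$ are complementary Lagrangian subspaces.

The operators $E_j^{\pm1}$ commute with $\beta$, so they preserve $L$. They commute with each other, and by (B) they are integral over $\Z$. So the ring which they generate is a finitely generated $\Z$-module, and they preserve some lattice $M_1\subset L$.

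Let $M_2\subset L'$ be the lattice dual to $M_1$. Since $E_j$ is symplectic, $E_j^{\pm1}M_2\subset M_2+L$. Hence $E_j^{\pm1}M_2\subset M_2+k^{-2}M_1$ for some integer $k\geq1$ and all $j$. The lattice $M:=k^{-1}M_1\oplus kM_2$ is self-dual and is preserved by every $E_j^{\pm1}$. \qed

\end{document}
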